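\documentclass[a4paper]{article}

\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[english]{babel}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Sp{\mathbb{S}^2}
\def\E{\mathscr{E}}
\def\G{\mathscr{G}}
\def\A{\mathscr{A}}
\def\C{\mathscr{C}}
\def\eps{\varepsilon}
\def\dm{\,d\mathfrak{m}}
\DeclareMathOperator*{\crit}{crit}
\DeclareMathOperator{\pv}{p.v.}

\begin{document}

\title{Spectral determination of nearly round triaxial ellipsoids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider ellipsoids of $\R^3$ which are close to a ball and whose three axes differ by comparable amounts. We prove that such an ellipsoid is determined up to isometries by its Neumann spectrum among all smooth bounded domains, and by its Dirichlet spectrum among all smooth bounded domains with connected boundary. The competing domain is not assumed to be symmetric, convex, analytic or close to the ellipsoid, and no arithmetic condition is imposed on the axes. This is a three-dimensional counterpart of the theorem of Hezari and Zelditch on ellipses of small eccentricity.
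\end{abstract}

\section{Introduction}

Kac's problem \cite{Kac} is to decide which domains of $\R^d$ can be recovered from the eigenvalues of their Dirichlet or Neumann Laplacian. Balls can, because the heat trace gives the volume and the area of the boundary. The next candidates are ellipses and ellipsoids. Their billiards are integrable, and the spectrum is tied to the billiard by the Poisson relation \cite{AM}: the wave trace can be singular at a positive time only if this time is the length of a closed trajectory.

In the plane, Marvizi and Melrose \cite{MM} extracted spectral invariants from the orbits which stay near the boundary, and Zelditch \cite{Zelditch} solved the problem within a generic class of analytic domains with a symmetry. Hezari and Zelditch \cite{HZ} then proved that \textit{ellipses of small eccentricity are determined by their spectrum among all smooth domains}. Their proof rests on the local Birkhoff theorem of Avila, De Simoi and Kaloshin \cite{ADK}. Koval \cite{Koval} obtained local uniqueness for almost every ellipse.

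Less is known in higher dimensions. Hezari and Zelditch \cite{HZn} showed that analytic domains with the symmetries of an ellipsoid are determined within that class, under non-degeneracy conditions on a bouncing ball orbit. Popov and Topalov \cite{PT1,PT2} proved rigidity and infinitesimal rigidity results for symmetric isospectral deformations of three-dimensional Liouville tables, which include ellipsoids. These results leave open whether an ellipsoid with three different axes can be recognized among \textit{arbitrary} smooth domains.
\vspace{0.2cm}

In this paper we answer this question near the ball. Given $0<a_1<a_2<a_3$, let
\[
\E:\quad \frac{x_1^2}{a_1}+\frac{x_2^2}{a_2}+\frac{x_3^2}{a_3}<1 .
\]

\begin{theorem}
\label{thm:main}
For every $\kappa\in(0,1/2]$ there is $\eps_0>0$ with the following property. Assume that
\[
a_3-a_1\leq\eps_0a_2
\qquad\text{and}\qquad
\min(a_2-a_1,\,a_3-a_2)\geq\kappa(a_3-a_1).
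\]
Let $\Omega\subset\R^3$ be a bounded domain with $\C^\infty$-smooth boundary such that either
\begin{enumerate}
\item $\Omega$ and $\E$ have the same Neumann spectrum, or
\item $\Omega$ and $\E$ have the same Dirichlet spectrum and $\partial\Omega$ is connected.
\end{enumerate}
Then $\Omega=\E$ up to isometries.
\end{theorem}

\begin{corollary}
Let $q_1,q_2,q_3$ be distinct real numbers. For all sufficiently small $\eps$, the ellipsoid with $a_i=1+\eps q_i$ is spectrally determined in the sense of Theorem \ref{thm:main}.
\end{corollary}

The proof does not go through a Birkhoff-type theorem. As in \cite{HZ}, heat invariants show that the support function of $\Omega$ is $h+g$, where $h$ is that of $\E$ and $g$ is small. The two bodies have the same mean width and the same area, which reads $\int g=0$ and
\begin{equation}
\label{eq:area}
\int_{\Sp}\Big(\tfrac12|\nabla g|^2-g^2\Big)=\A(g),
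\qquad \A(g):=\int_{\Sp}g\,(\Delta h+2h).
\end{equation}
The main observation, Lemma \ref{lemma:first_var}, is that $\A(g)$ is \textit{exactly} an integral of the first variations of the actions of the invariant tori of the geodesic flow on $\partial\E$, against a weight which is small and vanishes on the separatrix. We show that the spectrum fixes these actions with great accuracy. Each first variation is then the opposite of a second variation, and computing the latter gives
\begin{equation}
\label{eq:goal}
\A(g)\leq 8\|\mathscr Rg\|_{L^2}^2+o\big(\|g\|_{H^1}^2\big),
\end{equation}
where $\mathscr R$ is the average over great circles. Once the harmonics of degree at most two are controlled, \eqref{eq:area} and \eqref{eq:goal} force $g=0$.

The main difficulty is that the relevant closed geodesics are long, so that their lengths may coincide with those of many other trajectories. We avoid all coincidences by following a well-chosen geodesic with billiard orbits having a large prime number of reflections. The idea of discarding a few reflection numbers and then using integrality appears, in the plane, in recent work of Zhou \cite[Section 2]{Zhou}.

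\begin{remark}
Our constant $\eps_0$ depends on $\kappa$, so ellipsoids of revolution are not covered. The connectedness of $\partial\Omega$ in the Dirichlet case is used only in Lemma \ref{lemma:heat}.
\end{remark}

\section{Isospectral domains are close to the ellipsoid}
\label{sec:close}

After a dilation we can write
\[
a_i=1+\eps q_i,\qquad q_1<q_2=0<q_3,\qquad q_3-q_1=1,\qquad |q_1|,q_3\geq\kappa .
\]
In the whole paper we assume that Theorem \ref{thm:main} fails. This gives a sequence of isospectral, non-isometric pairs $(\E,\Omega)$ with $\eps\to0$. The symbol $o(1)$ refers to this sequence, and the constants in $O$, $\lesssim$, $\asymp$ are uniform along it.

The support function of $\E$ is $h(\nu)=(\sum a_i\nu_i^2)^{1/2}$. In this section $f_k$ denotes the component of degree $k$ of a function $f$ on $\Sp$, and we identify $f_2$ with a traceless symmetric matrix.

\begin{lemma}
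\label{lemma:heat}
The domain $\Omega$ is strictly convex. Place it so that its support function $h+g$ minimizes $\|g\|_{L^2}$, and let $\tau=\|g\|_{H^1}>0$. Then $\tau\to0$, $\|g\|_{\C^n}\leq\tau^{1-o(1)}$ for every $n$, Equation \eqref{eq:area} holds, and
\begin{equation}
\label{eq:orth}
g_0=g_1=0,\qquad \int_{\Sp}g\,\frac{\nu_i\nu_j}{h}=0\quad(i\neq j).
\end{equation}
\end{lemma}

\begin{proof}
Let $\kappa_1,\kappa_2$ be the principal curvatures of $\partial\Omega$. By \cite{BG}, the heat trace determines the area, $\int(\kappa_1+\kappa_2)$, and
\[
\int\big(8\kappa_1\kappa_2-3(\kappa_1-\kappa_2)^2\big)
\qquad\text{resp.}\qquad
\int\big(14(\kappa_1+\kappa_2)^2+(\kappa_1-\kappa_2)^2\big)
\]
in the Dirichlet, resp. Neumann case. These numbers converge to their values on the unit sphere. In the first case $\int\kappa_1\kappa_2\leq4\pi$, since $\partial\Omega$ is connected. In the second case each component of $\partial\Omega$ satisfies Willmore's inequality $\int(\kappa_1+\kappa_2)^2\geq16\pi$. In both cases $\partial\Omega$ is thus connected and $\int(\kappa_1-\kappa_2)^2\to0$. By the theorem of De Lellis and M\"uller \cite{DM}, the second fundamental form $\mathrm{II}$ is $L^2$-close to a constant multiple of the metric, and the constant tends to $1$ because of $\int(\kappa_1+\kappa_2)$. So $B=\mathrm{II}-\mathrm{id}$ tends to $0$ in $L^2$.

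For $k\geq1$, another heat coefficient has the form $c_k\int|\nabla^k\mathrm{II}|^2$ plus integrals of contractions of
\[
\nabla^{i_1}\mathrm{II}\otimes\dots\otimes\nabla^{i_r}\mathrm{II},
\qquad r\geq3,\quad i_j\leq k,\quad \textstyle\sum(i_j+1)=2k+2 .
\]
This follows from homogeneity, integration by parts and the Gauss--Codazzi equations. Testing on the product of a planar domain with a circle shows that $c_k$ is a non-zero multiple of the planar constant, which does not vanish by Melrose \cite{Melrose83}; see \cite[Section 2]{HZ}.

As $\|B\|_{L^2}$ is small, the Michael--Simon inequality \cite{MS} gives $\|f\|_{L^2}\lesssim\|f\|_{W^{1,1}}$ on $\partial\Omega$. Hence the Gagliardo--Nirenberg inequalities
\[
\|\nabla^iB\|_{L^p}\lesssim\|B\|_{H^k}^{\vartheta}\|B\|_{L^2}^{1-\vartheta},
\qquad \vartheta=\frac{i+1-2/p}{k}\leq1,\quad 2\leq p<\infty,
\]
hold uniformly. Substitute $\mathrm{II}=\mathrm{id}+B$ and apply H\"older's inequality. The terms with $r\geq3$ are bounded by $o(1)\|B\|_{H^k}^2+C(1+\|B\|_{H^k})^{2-1/k}$. Therefore $B$ is bounded in every $H^k$, and tends to $0$ with all its derivatives. So $\Omega$ is strictly convex and $g\to0$ in $\C^\infty$. The bound on $\|g\|_{\C^n}$ follows by interpolation.

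A convex body with support function $f$ has area $\int(f^2-\frac12|\nabla f|^2)$ and satisfies $\int(\kappa_1+\kappa_2)=2\int f$. This gives \eqref{eq:area} and $g_0=0$. The other relations in \eqref{eq:orth} express minimality under translations and rotations.
\end{proof}

Let $\mathscr P_k$ be the space of polynomials of degree at most $k$ in $\nu_1^2,\nu_2^2,\nu_3^2$, restricted to $\Sp$.

\begin{lemma}
\label{lemma:lame}
For each $k\geq1$, the ellipsoid has $2k+1$ simple eigenvalues $\lambda_{k,j}$, with mutual distances $\asymp\eps$, which converge to an eigenvalue $\lambda_k$ of the ball. Their derivatives with respect to the support function are $g\mapsto\int g\varphi_{k,j}$, where
\[
\varphi_{k,j}=\sum_{i\geq0}\eps^i\varphi^{(i)}_{k,j},\qquad\varphi^{(i)}_{k,j}\in\mathscr P_{k+i},
\]
and the functions $\varphi^{(0)}_{k,j}$ span $\mathscr P_k/\mathscr P_{k-1}$.
\end{lemma}

\begin{proof}
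Let $\lambda_k>k(k+1)$ be the lowest eigenvalue of the unit ball with angular degree $k$. Its multiplicity is exactly $2k+1$ for both boundary conditions, see \cite{HPS}. The nearby eigenvalues of the body with support function $1+f$ are those of a symmetric matrix $M_k(f)$, analytic in $f\in\C^3$ and acting on harmonics of degree $k$. In Hadamard's formula, an eigenfunction $U$ contributes the boundary density $-|\nabla U|^2$, resp. $|\nabla U|^2-\lambda U^2$. So if $f$ is a harmonic of degree $n$, then $dM_k(0)f$ is a non-zero multiple of the form $\int fYY'$. Indeed, in the Neumann case the factor is proportional to $k(k+1)-\frac12n(n+1)-\lambda_k<0$.

For $f=\sum q_i\nu_i^2$, this form is a non-constant affine function of $\sum q_iL_i^2$, where the $L_i$ generate rotations. Its eigenvectors are the Lam\'e products $Y=y(s_1)y(s_2)$ in sphero-conal coordinates \cite[Chapter 23]{WW}. Here
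\[
4\Pi y''+2\Pi'y'=(k(k+1)s+b)y,\qquad\Pi=\textstyle\prod(s-q_i),
\]
the eigenvalue is a non-constant affine function of $b$, and $p=y^2$ is a monic polynomial of degree $k$. Following Hermite, we use the equation
\[
4\Pi p'''+6\Pi'p''+2\Pi''p'-4(k(k+1)s+b)p'-2k(k+1)p=0 .
\]
Its left-hand side maps $s^n$ to $(4n+2)(n(n+1)-k(k+1))s^n$ plus lower terms. Hence the coefficient of $s^{k-i}$ in $p$ is a polynomial in $b$ of degree exactly $i$. In particular $b$ determines $p$, so the $2k+1$ values of $b$ are distinct. By Vandermonde's determinant, the polynomials $p$ span all polynomials of degree at most $k$. Now $\mathscr P_k$ consists of the symmetric polynomials of degree at most $k$ in each of $s_1,s_2$, and the coefficient of $s_2^k$ identifies $\mathscr P_k/\mathscr P_{k-1}$ with the polynomials of degree at most $k$ in $s_1$. So the squares $Y^2$ span this quotient, and so do the $\varphi^{(0)}_{k,j}$.

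Since $(M_k(h-1)-\lambda_k)/\eps$ has simple spectrum at $\eps=0$, the eigenfunctions are analytic in $\eps$, and each one is even or odd in every coordinate. Pull them back to the ball by a linear map. The energy becomes $\int\sum a_i^{-1}|\partial_iU|^2$, so each power of $\eps$ raises the angular degree by at most $2$. The same is true when the boundary density is expressed in the variable $\nu$. This gives $\varphi^{(i)}_{k,j}\in\mathscr P_{k+i}$.
\end{proof}

\begin{proposition}
\label{prop:flat}
We have $\|g_2\|=o(\tau)$, and $\tau=O(\eps^n)$ for every $n$.
\end{proposition}

\begin{proof}
Since $h=1+\frac\eps2\sum q_i\nu_i^2+O(\eps^2)$, Equations \eqref{eq:area} and \eqref{eq:orth} give
\begin{equation}
\label{eq:rough}
\tau^2\lesssim\A(g)\lesssim\eps\|g_2\|+\eps^2\tau ,
\end{equation}
so $\tau\lesssim\eps$. By \eqref{eq:orth}, the off-diagonal entries of $g_2$ are $O(\eps\tau)$. The traceless part of $M_1(f)$ is a non-zero multiple of $f_2$, up to $O(\|f\|^2_{\C^3})$. By isospectrality, the diagonal entries of $h_2+g_2$ are therefore a permutation of those of $h_2$, up to $\eps^{2-o(1)}$. This permutation is trivial, since otherwise permuting the axes would decrease $\|g\|_{L^2}$. So $\|g_2\|\leq\eps^{2-o(1)}$, and \eqref{eq:rough} gives $\tau\leq\eps^{3/2-o(1)}$.

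The matrix $V_k=M_k(h+g-1)-M_k(h-1)$ is now much smaller than the gaps between the $\lambda_{k,j}$. As these eigenvalues do not move,
\begin{equation}
\label{eq:eigen}
\Big|\int g\varphi_{k,j}\Big|\lesssim\|g\|_{\C^3}^2+\frac{\|V_k\|^2}{\eps}\leq\frac{\tau^{2-o(1)}}{\eps}.
\end{equation}
For $k=1$ this controls the diagonal of $g_2$, and we get $\|g_2\|\leq\eps^{1/2-o(1)}\tau$.

Assume that $\tau\geq\eps^n$ along a subsequence, so that $\tau^{-o(1)}=\eps^{-o(1)}$. Then $\|V_1\|\leq\eps^{1/2-o(1)}\tau$, and for $k=1$ the bound \eqref{eq:eigen} improves to $\eps^{-o(1)}\tau^2$. The coefficient of $\eps^i$ in $\Delta h+2h$ lies in $\mathscr P_i$. Applying Lemma \ref{lemma:lame} order by order, we find
\[
\Delta h+2h=\text{const}+\sum_{k=1}^n\sum_jc_{k,j}\varphi_{k,j}+O(\eps^{n+1}),\qquad c_{k,j}=O(\eps^k).
\]
Hence $\tau^2\lesssim\A(g)\lesssim\eps^{1-o(1)}\tau^2+\eps^{n+1}\tau$, a contradiction.
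\end{proof}

From now on $\eps=\tau^{o(1)}$, so negative powers of $\eps$ are absorbed by any positive power of $\tau$.

\section{First variations of the actions}
\label{sec:actions}

We recall the classical description of the billiard in $\E$, see \cite{Moser,DR}. The elliptic coordinates $\mu_0\leq a_1\leq\mu_1\leq a_2\leq\mu_2\leq a_3$ of a point $x$ are the eigenvalues of $\mathrm{diag}(a_i)-x\otimes x$, and $\partial\E=\{\mu_0=0\}$. Let $n_0,n_1,n_2$ be unit eigenvectors, and put
\[
P(\mu)=\prod_i(a_i-\mu),\qquad D_i=\prod_{j\neq i}(\mu_j-\mu_i).
\]
For a unit vector $v$, the polynomial
\begin{equation}
\label{eq:caustic}
R(\mu)=\sum_i(v\cdot n_i)^2\prod_{j\neq i}(\mu_j-\mu)=(\mu-\alpha_1)(\mu-\alpha_2)
\end{equation}
has coefficients polynomial in $(x,v,a)$ and depends only on the line $x+\R v$. Its roots are the \textit{caustic parameters}. They satisfy $\mu_0\leq\alpha_1\leq\mu_1\leq\alpha_2\leq\mu_2$, and along the line
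\begin{equation}
\label{eq:motion}
\dot\mu_i^2=4P(\mu_i)R(\mu_i)/D_i^2 .
\end{equation}
Inside $\E$, the coordinate $\mu_i$ oscillates in the band $\mathscr B_i$, where
\[
\mathscr B_0=[0,a_1\wedge\alpha_1],\quad
\mathscr B_1=[a_1\vee\alpha_1,a_2\wedge\alpha_2],\quad
\mathscr B_2=[a_2\vee\alpha_2,a_3].
\]
We set $S_i(\alpha)=\int_{\mathscr B_i}\sqrt{R/P}\,d\mu$.

The space of oriented lines carries the Liouville form $\beta=-x\cdot dv$. Let $\G=\{\alpha_1=0\}$ be the set of lines tangent to $\partial\E$. Near $\G$, the functions $S_1/\pi$ and $S_2/\pi$ are action variables. The billiard map is the time-one map of the Hamiltonian $S_0$, with the convention that the angles move by minus its gradient with respect to the actions. Near $\G$ we use the analytic parameters
\[
t=\Big(\frac32S_0\Big)^{2/3}=\alpha_1\Big(\frac{\alpha_2}{a_1a_2a_3}\Big)^{1/3}(1+O(\alpha_1)),
\qquad u=\frac{\alpha_2-1}{\eps}\in[q_1,q_3].
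\]
We call $u=0$ the \textit{separatrix} and $u=q_1,q_3$ the \textit{ends}, and we write
\[
d=\mathrm{dist}(u,\{q_1,0,q_3\}),\qquad\Lambda=\log(2/|u|).
\]
Let $\Sigma=S_1+S_2$. Let $S=S_1$ if $u<0$ and $S=-S_2$ if $u>0$. Our actions will be $J=\Sigma/\pi$ and $I=S/\pi$, with conjugate angles $\theta_0,\theta_1$. On a level of $t$ we have $J=j(I,t)$, and the rotation number is
\[
\omega=-j_I=-\Sigma_u/S_u .
\]

\begin{lemma}
\label{lemma:twist}
The following holds uniformly for small $t$. The function $\Sigma$ is analytic, $\Sigma_u\asymp-\eps$ and $\Sigma_{uu}=O(\eps^2)$. The function $S$ is analytic for $u\neq0$, up to the ends where it vanishes. On each side of $0$ it has the form $A_1+A_2u\log|u|$ with $A_1,A_2$ analytic. Moreover
\[
S_u\asymp\Lambda,\qquad\omega\asymp\eps/\Lambda,\qquad u\,\omega_u\asymp\eps/\Lambda^2 .
\]
At $t=0$, with $\tilde S$ bounded and of the same form as $S$,
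\begin{equation}
\label{eq:C01}
-\Sigma_t=\tfrac12\Sigma+\eps\big(\mathrm{const}+\tfrac{\pi}{12}u\big)+O(\eps^2),
\qquad -S_t=\tfrac12S+\eps\tilde S .
\end{equation}
\end{lemma}

\begin{proof}
With $\mu=1+\eps s$, the functions $S_1$ and $S_2$ are the integrals of
\[
\Big(\frac{(1-\alpha_1+\eps s)(s-u)}{\prod(q_i-s)}\Big)^{1/2}ds
\]
over $[q_1,u\wedge0]$ and $[u\vee0,q_3]$. Their sum is half of a contour integral around $[q_1,q_3]$, and the residue at infinity gives
\[
\Sigma=\pi\sqrt{1-\alpha_1}+\frac{\pi\eps(q_1+q_3-u)}{4\sqrt{1-\alpha_1}}+O(\eps^2).
\]
For $u>0$, the function $S_1$ is the integral of $\sqrt{u-s}$ over the fixed interval $[q_1,0]$, against a density $\asymp|s|^{-1/2}(s-q_1)^{-1/2}$. For $u<0$, the same remark applies to $S_2$. This gives the form of $S$, together with $S_u\asymp\Lambda$ and $-uS_{uu}\asymp1$. Fixing $t$ instead of $\alpha_1$ does not affect these estimates, as $\partial_u\alpha_1=O(\eps t)$. The estimates on $\omega$ follow. Finally \eqref{eq:C01} follows from the two displayed formulas, since $\partial_t=(a_1a_2a_3/\alpha_2)^{1/3}\partial_{\alpha_1}$ at $t=0$.
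\end{proof}

\begin{lemma}
\label{lemma:angles}
A regular level of $(t,u)$ consists of two tori, exchanged both by time reversal and by a symmetry of $\E$. The field $\partial_{\theta_0}$ generates a free circle action near $\G$, which is $O(\eps)$-close to the rotation of each line around its angular momentum. The function $u$ is a Morse function on the quotient of $\G$. The angles can be chosen so that the action-angle chart and its inverse have derivatives of order $n$ bounded by $C_nd^{-A(n+1)}$, with $A$ depending only on $\kappa$, and so that the coordinate fields on $\G$ satisfy
\[
|\partial_{\theta_1}|\lesssim\Lambda,\quad|\partial_u|\lesssim\Lambda/d\quad\text{away from the ends},
\]
\[
|\partial_{\theta_1}|\lesssim d^{1/2},\quad|\partial_u|\lesssim d^{-1/2}\quad\text{near the ends}.
\]
\end{lemma}

\begin{proof}
The polynomial $R(1)=-\eps u(1-\alpha_1)$ vanishes at $\eps=0$, so $t$, $u$ and $J$ are analytic functions of the line and of $\eps$ down to $\eps=0$. For $\eps=0$, $J$ is the norm of the angular momentum and $u=\sum q_ie_i^2$, where $e$ is its direction. The first assertions follow by perturbation.

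We measure the angles from the Lagrangian plane of lines parallel to the second axis, which crosses the separatrix away from the saddles. Near the ends, $I$ is smooth and its flow rotates the normal plane of the critical circle, so that $(\sqrt d,\theta_1)$ behave like polar coordinates.

Near the separatrix, let $Y$ be the Hamiltonian field of $u$. The field $\partial_{\theta_1}$ is a combination of $\partial_{\theta_0}$ and $Y$. Its coefficients are $O(\Lambda)$, and their $u$-derivatives are $O(1/d)$. The polynomial bounds follow from Gronwall's inequality over times $O(\Lambda)$. For the sharp bound, let $V=\nabla u/|\nabla u|^2$, for a circle-invariant metric on $\G$. Then $[V,Y]$ is a combination of $\partial_{\theta_0}$ and $Y$ with coefficients $O(|\nabla u|^{-2})=O(1/d)$. These two fields are invariant by the flow of $Y$, so transporting $V$ during a time $O(\Lambda)$ changes it by $O(\Lambda/d)$.
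\end{proof}

A line close to $\G$ can be written as $\nabla h(\nu)+D\nu+\R v$, where $v\perp\nu$, $h$ is extended by homogeneity, and $D$ is the signed distance to $\E$. With $e=\nu\times v$, the symplectic volume is $(\nabla^2h(e,e)+D)\,dD\,de\,d\nu$. On $\G$ we put
\[
d\mathfrak m=\nabla^2h(e,e)\,de\,d\nu .
\]
The set $\G_\Omega$ of lines tangent to $\partial\Omega$ has the equation
\begin{equation}
\label{eq:graph}
D=g(\nu)+O\big(|\nabla g(\nu)|^2+\tau^{3-o(1)}\big).
\end{equation}
Thus the integral of $g\dm$ over an invariant torus measures the first variation of its action. For ellipses, kernels of this kind are computed and compared in \cite{Fierobe}. In dimension three they satisfy the following exact relation.

\begin{lemma}
\label{lemma:first_var}
Let $w(u)=1-\alpha_2^{-2}=2\eps u+O(\eps^2u^2)$. Then
\[
\int_\G w\,g\dm=\pi\A(g).
\]
\end{lemma}

\begin{proof}
The principal radii of $\partial\E$ are $\mu_1/h$ and $\mu_2/h$, and $\mu_1\mu_2=a_1a_2a_3/h^2$. For a tangent line, \eqref{eq:caustic} gives
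\[
\alpha_2=\mu_1(e\cdot n_1)^2+\mu_2(e\cdot n_2)^2=h\,\nabla^2h(e,e).
\]
Integrating over the circle $e\perp\nu$, we obtain $\int\nabla^2h(e,e)\,de=\pi(\Delta h+2h)$ and
\[
\int\alpha_2^{-2}\,\nabla^2h(e,e)\,de=\frac1h\int\frac{de}{\alpha_2}=\frac{2\pi}{h\sqrt{\mu_1\mu_2}}=\frac{2\pi}{\sqrt{a_1a_2a_3}} .
\]
The last expression does not depend on $\nu$, and $\int g=0$.
\end{proof}

\section{Isolated lengths}
\label{sec:isolated}

\subsection{Lengths of closed trajectories}

By a \textit{closed trajectory} we mean a periodic billiard trajectory or a closed geodesic of the boundary. We divide the set of caustic parameters into \textit{strata}, according to the equalities which hold among $0,a_1,a_2,a_3,\alpha_1,\alpha_2$. The next lemma applies to all closed trajectories, including those in the chaotic zones of $\Omega$.

\begin{lemma}
\label{lemma:pseudo}
There is an absolute constant $c_0>0$ with the following property. Let $\gamma$ be a closed trajectory of $\Omega$ or of $\E$, of length $\ell\leq\tau^{-c_0}$. Then its caustic parameters stay within $\tau^{c_0}$ of some $\alpha^*$, and there are integers $m_0,m_1,m_2\geq0$ such that $F=\sum m_iS_i$ satisfies
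\[
|F(\alpha^*)-\ell|+|\nabla F(\alpha^*)|\leq\tau^{c_0},
\]
the gradient being taken along the stratum of $\alpha^*$. If $\mathscr B_i(\alpha^*)$ is a point then $m_i=0$. Otherwise $m_i$ is the number of oscillations of $\mu_i$, which for $i=0$ is the number of reflections.
\end{lemma}

\begin{proof}
The normal of $\partial\Omega$ is within $\tau^{1-o(1)}$ of $\pm n_0$. By \eqref{eq:caustic}, a reflection which turns $v$ by an angle $\phi$ changes $R$ by at most $\phi\tau^{1-o(1)}$. The same holds infinitesimally along a geodesic. Since the curvatures of $\partial\Omega$ are close to $1$, the total curvature of $\gamma$ is $O(\ell)$. So $\alpha_1,\alpha_2$ vary by less than $\tau^{1/3}$.

Consider $0,a_1,a_2,a_3$ and the initial values of $\alpha_1,\alpha_2$. At most nine of their mutual distances involve an $\alpha_k$. Hence for one of the numbers $\delta=\tau^{10^{-6n}}$, $2\leq n\leq11$, no distance lies in $(\delta^{10^6},\delta]$. We take $c_0=10^{-66}$, so that $\ell\leq1/\delta$. We \textit{merge} the points at distance at most $\delta^{10^6}$, by moving only $\alpha_1,\alpha_2$. This defines $\alpha^*$, a polynomial $R^*$ and bands $\mathscr B_i^*$.

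Let $p$ be $R^*$, or a derivative of $R^*$ along the stratum. Then $p$ vanishes at every merged point. By Lagrange's formula, $\sum_ip(\mu_i)/D_i$ equals $1$ in the first case and $0$ in the second. So it is enough to prove that
\begin{equation}
\label{eq:abel}
\int_\gamma\frac{p(\mu_i)}{D_i}\,ds=(-1)^im_i\int_{\mathscr B_i^*}\frac{p\,d\mu}{\sqrt{PR^*}}+O(\delta^2).
\end{equation}
Put $\delta_1=\delta^{100}$ and $\delta_2=\delta^{10^4}$. We call \textit{middle} of $\mathscr B_i^*$ the set of its points at distance at least $\delta_2$ from the endpoints.

\textit{The middle.} There $|\dot\mu_i|\gtrsim\delta_2^3$ by \eqref{eq:motion}. A reflection changes $\dot\mu_1$ and $\dot\mu_2$ by at most $\tau^{1/2}$, and none occurs while $\mu_0$ is in the middle. So $\mu_i$ crosses the middle monotonically, an even number $2m_i$ of times. Since $\mu_i$ is Lipschitz, $m_i\lesssim\delta^{-2}$. By \eqref{eq:motion}, these crossings give the right-hand side of \eqref{eq:abel}. Indeed $R/R^*=1+O(\delta^{10^6}/\delta_2)$ in the middle, and the omitted parts of the integral over $\mathscr B_i^*$ are $O(\delta^{-3}\delta_2^{1/2})$.

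\textit{Near an endpoint which is not merged.} There $|D_i|\gtrsim\delta^2$. If the endpoint is $0$, each visit consists of one transversal reflection, with $|\dot\mu_0|\gtrsim\delta$. Otherwise it is a simple root of $PR^*$. Then $|\dot\mu_i|\lesssim\delta^{-2}\delta_2^{1/2}$, and along straight segments
\[
\ddot\mu_i=2(PR)'(\mu_i)/D_i^2-\dot\mu_i\dot D_i/D_i
\]
has a fixed sign and modulus $\gtrsim\delta^4$. The boundary changes $\dot\mu_i$ by at most $\tau^{1/2}$ in total. In both cases a visit lasts $O(\delta^{-6}\delta_2^{1/2})$. There are at most $2m_i$ visits, so their contribution is negligible.

\textit{Near a merged endpoint.} There $|p(\mu_i)|\lesssim\delta_2$. Let $\mathscr N$ be the set where two elliptic coordinates differ by less than $\delta_1$. Outside $\mathscr N$ the integrand is $O(\delta_2/\delta_1^2)$. If $\mu_k-\mu_{k-1}<\delta_1$, then $a_k$ and $\alpha_k$ both lie in $[\mu_{k-1},\mu_k]$, so they are merged and $p(a_k)=0$. Thus the integrand is $O(\eps^{-2})$ in $\mathscr N$, and it remains to bound the time spent there.

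The set $\mathscr N$ lies within $r=\delta_1^{1/2-o(1)}$ of the two focal conics, and a segment meets it in a set of length at most $r^{1/2-o(1)}$. The chords longer than $r^{1/4}$ therefore contribute at most $\ell r^{1/4-o(1)}$. The rest of $\gamma$ stays within $O(r^{1/2})$ of the boundary, so it meets $\mathscr N$ only within $O(r^{1/2})$ of the four umbilics. A curve of total curvature $O(\ell)$ spends a time $O(\ell r^{1/2})$ in these four balls. The total time is less than $\delta^{10}$, and \eqref{eq:abel} follows.
\end{proof}

The functions $S_i$ are integrals of semialgebraic functions, so they are definable in the o-minimal structure $\R_{\mathrm{an,exp}}$ \cite{CLR}. We will use the following form of the quantitative Sard theorem \cite{YC}:
\begin{equation}
\label{eq:sard}
\parbox{0.85\textwidth}{\textit{In a definable family of $\C^1$ functions $F$ on uniformly bounded open sets, the image of $\{|\nabla F|\leq\delta\}$ is covered by $O(1)$ intervals of length $O(\delta)$.}}
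\end{equation}
Indeed the image has boundedly many components, and a definable section over it is made of boundedly many curves of bounded length.

\subsection{Choice of a closed geodesic}

We fix a small $\eta>0$ and introduce five scales
\[
\rho=\tau^\eta,\qquad K=\rho^{-B_1},\qquad\sigma=K^{-B_2},\qquad T=\sigma^{-B_3},\qquad Q_0=T^{B_4}.
\]
The constants $B_1,\dots,B_4$ are chosen large, in this order, independently of $\eta$. The letter $A$ denotes exponents which depend neither on $\eta$ nor on the number of derivatives. An exponent $A$ attached to one scale does not depend on the choice of the later scales. Finally $\eta$ is \textit{any} positive number small enough for all the powers $Q_0^A$ below to be less than $\tau^{-c_0/4}$.

For $m=(m_1,m_2)$ we write $m_1S_1+m_2S_2=N\Sigma+rS$, where $r=m_1-m_2$, $N=m_2$ if $u<0$, and $N=m_1$ if $u>0$. For small $t$ there are five \textit{types} of strata. For the three \textit{singular} types, $u$ is fixed at $q_1$, $0$ or $q_3$. For the two \textit{regular} types, $u$ is the negative or the positive solution of $\omega(t,u)=r/N$, that is a critical point of $N\Sigma+rS$. By analyticity we allow it to lie slightly beyond the ends. In each case let $L_m(t)$ be the value of $m_1S_1+m_2S_2$, and put
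\[
L(m)=L_m(0),\qquad c(m)=-L_m'(0).
\]
These are homogeneous functions of degree one of $m$, and they are linear for singular types. By \eqref{eq:C01}, $c/L=\frac12+O(\eps)$.

At a regular critical point, the $tu$-derivative of $N\Sigma+rS$ is $O(\eps N)$, and its second $u$-derivative has modulus $NS_u|\omega_u|\gtrsim\eps N$. Hence $L_m''=O(|m|)$, uniformly up to the separatrix. For $Q\gg|m|$ we deduce
\begin{equation}
\label{eq:lmQ}
\ell(m,Q):=\crit_t\Big(L_m(t)+\frac23Qt^{3/2}\Big)=L(m)-\frac{c(m)^3}{3Q^2}+O\Big(\frac{|m|^5}{Q^4}\Big).
\end{equation}
If $m\in(2\Z)^2$ is of regular type, the critical point defines two tori of periodic trajectories of $\E$, with $Q$ reflections and length $\ell(m,Q)$. We denote their union by $\mathscr T(m,Q)$, and we write $u(m)$ for the critical point at $t=0$.

\begin{lemma}
\label{lemma:good_m}
Every interval $U\subset\{d\geq\rho\}$ of length $\sigma$ contains a point $u(m)$, with $m\in(2\Z)^2$ of regular type and $|m|\asymp T$, such that
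\begin{enumerate}
\item $|p_0+\omega p_1|\geq\sigma^A$ at $u(m)$, for all $p\in\Z^2$ with $0<|p|\leq2K$;
\item if $m'\in\Z^2$ is of any type and its pair $(L,c)$ is within $T^{-10}$ of that of $m$, then $m'=m$ and the types agree.
\end{enumerate}
\end{lemma}

\begin{proof}
\textit{Step 1: two invariants.} Let $b=c/L$. For a regular type, $\partial_r^2L=S_u/(N\omega_u)$ has the sign of $u$. By homogeneity the Hessian of $c$ is a multiple $\varrho(u)$ of that of $L$. We claim that for two points of the same regular type
\begin{equation}
\label{eq:marking}
|u-u'|\lesssim\eps^{-1}|b(u)-b(u')|+|\varrho(u)-\varrho(u')| .
\end{equation}
With $C_0=-\Sigma_t$ and $C_1=-S_t$ we have $c=N(C_0+\omega C_1)$, so
\[
\varrho=\frac1{S_u}\,\partial_u\Big(C_1+\frac{\partial_uC_0+\omega\,\partial_uC_1}{\omega_u}\Big).
\]
Near $0$, write $S_u=\gamma_0\Lambda_*+O(u\Lambda)$, with $\gamma_0\asymp1$ and $\Lambda_*-\Lambda$ a bounded constant. Lemma \ref{lemma:twist} and the relation $\Sigma_u+\omega S_u=0$ give
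\[
\omega=\frac{\eps\gamma_1}{\Lambda_*}(1+O(u)),\qquad
\partial_uC_0+\omega\,\partial_uC_1=\eps\Big(\gamma_2+\frac{\gamma_3}{\Lambda_*}+O(u)\Big),
\]
where $\gamma_1\asymp1$, $\gamma_2=\frac\pi{12}+O(\eps)$ and $\gamma_3=O(1)$. These expansions hold in complex sectors around the real half-axes, so they can be differentiated. We get
\[
\varrho=\frac{\gamma_2}{\gamma_0\gamma_1}\Lambda+\mathrm{const}+O(1/\Lambda),
\]
and $-u\varrho_u\asymp1$ for $|u|\leq u_0$, with $u_0>0$ fixed. This proves \eqref{eq:marking} when $|u|,|u'|\leq u_0$. On the other hand \eqref{eq:C01} gives $b=\frac12+\eps(\mathrm{const}+\frac u{12})+O(\eps^2)$ uniformly, and in the $\C^1$ sense for $|u|\geq u_0/2$. This proves the remaining cases.

It also follows that $b(U)$ has length at least $\sigma^A$. This is clear where $|u|\geq u_0/2$. Elsewhere, for any constant $b_0$, the function $\partial_r^2(c-b_0L)=(\varrho-b_0)\partial_r^2L$, taken at $N=1$, has modulus at least $\sigma^A$ on a quarter of $U$.

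\textit{Step 2: the competitors.} For each type, regard $b$ as a definable function of $m_1/(m_1+m_2)$. For $|m|\asymp1$, the derivatives of order $n$ of $L$ and $c$ are $O(\eps^{-n})$, uniformly up to the separatrix, because $u$ is exponentially small in $\eps/\omega$. By \eqref{eq:sard} and Step 1, there is an interval $U'\subset U$ of length $\sigma^A$ such that $b(U')$ stays $\sigma^A$ away from the boundary values of the five functions $b$, and from the values which they take where their derivative is less than $\sigma^A$. Shrinking $U'$, we also obtain property 1 on $U'$.

Let $m$ range in the cone $\{u(m)\in U'\}$. The real vectors $m'$, of all types, with the same pair $(L,c)$ as $m$ are then given by a bounded number of smooth branches $m'=\Phi(m)$. These are homogeneous of degree one, and their first three derivatives are $O(\sigma^{-A})$ for $|m|\asymp1$. One branch is the identity within the type of $m$. If $|m|\asymp T$ and property 2 fails for $m$, then another branch satisfies $\mathrm{dist}(\Phi(m),\Z^2)\leq\sigma^{-A}T^{-10}$.

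\textit{Step 3: no other branch follows the lattice.} Take a long but bounded progression $m+(2n,0)$ in $(2\Z)^2$, with $|m|\asymp T$ and $u(m)$ near the middle of $U'$. Assume that property 2 fails for all its terms. Then three of them share a branch $\Phi$. The second divided difference of $\Phi$ at these three points is $O(\sigma^{-A}/T)$, and it is within $O(\sigma^{-A}T^{-10})$ of a rational vector of bounded denominator. This vector must be $0$. Rescaling to $|m|\asymp1$, we obtain $\partial_{m_1}^2\Phi=O(\sigma^{-A}/T)$ at $m$.

Now differentiate twice in $m_1$ the identity $(L,c)(\Phi(m))=(L,c)(m)$. Up to $O(\sigma^{-A}/T)$, the numbers $\partial_{m_1}^2L$ and $\partial_{m_1}^2c$ are the values on $\partial_{m_1}\Phi$ of the Hessians of $L$ and $c$ at $m'$. Since $|\partial^2_{m_1}L|\geq\sigma^A$, the type of $m'$ is regular, and it is that of $m$ because of the sign. Moreover the two values of $\varrho$ differ by $O(\sigma^{-A}/T)$. The two values of $b$ are equal, so $u(m')\in U'$ by \eqref{eq:marking}. As $b$ is injective on $U'$, the branch $\Phi$ is the identity, a contradiction.
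\end{proof}

\subsection{Choice of the number of reflections}

The next lemma is a variant of Jarn\'ik's argument \cite{Jarnik} on lattice points of convex curves.

\begin{lemma}
\label{lemma:primes}
There is an absolute constant $\eta_0>0$ such that the following holds for large $Q_0$. Let $\gamma\geq1$, $\gamma'/\gamma\in[\frac12,2]$ and $\Delta\in\R$. Assume that for at least $Q_0^{1-\eta_0}$ primes $Q\in[Q_0,2Q_0]$ there is an integer $Q'\geq Q_0^{1-\eta_0}$ with
\[
\big|\Delta+\gamma'Q'^{-2}-\gamma Q^{-2}\big|\leq Q_0^{-4+5\eta_0}.
\]
Then $|\Delta|/\gamma+|\gamma'/\gamma-1|\leq Q_0^{-1}$.
\end{lemma}

\begin{proof}
Write $X\preceq Y$ if $|X|\leq Q_0^{O(\eta_0)}Y$. The solutions with $Q'>Q_0^{1+\eta_0}$ have $Q$ in an interval of length $O(Q_0^{1-2\eta_0})$, and we discard them. The others satisfy $Q'-\phi(Q)\preceq Q_0^{-1}$, where
\[
\phi(Q)=kQ(1-zQ^2)^{-1/2},\qquad k=\sqrt{\gamma'/\gamma},\qquad z=\Delta/\gamma .
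\]
Between these solutions $(1-zQ^2)^{\pm1}\preceq1$, and $\phi'$ is monotone.

At least half of the differences between consecutive solutions $(Q,Q')$ are vectors of size $\preceq1$. So one such vector $(n,n')$ occurs $Q_0^{1-O(\eta_0)}$ times. By monotonicity, $\phi'-n'/n\preceq Q_0^{-1}$ between its first and last occurrences. The integer $nQ'-n'Q$ thus takes $\preceq1$ values there. Consequently $Q_0^{1-O(\eta_0)}$ solutions lie on a single line $nQ'-n'Q=n''$.

Choose three of them with mutual distances at least $Q_0^{1-O(\eta_0)}$. Then $\phi''=3kzQ(1-zQ^2)^{-5/2}\preceq Q_0^{-3}$ at some point. So $z\preceq Q_0^{-4}$ and $Q'-kQ\preceq Q_0^{-1}$. Comparing two of these solutions gives $n''\preceq Q_0^{-1}$, that is $n''=0$. As $Q$ is a prime larger than $n$, it divides $Q'$. The integer $Q'/Q$ is close to $k$, so it is $1$, and $k-1\preceq Q_0^{-2}$.
\end{proof}

\begin{proposition}
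\label{prop:orbit}
Let $m$ be given by Lemma \ref{lemma:good_m}. For all but $Q_0^{1-\eta_0/2}$ primes $Q\in[Q_0,2Q_0]$, the domain $\Omega$ has a periodic trajectory of length exactly $\ell(m,Q)$, with $Q$ reflections, whose caustic parameters are within $\tau^{c_0/2}$ of those of $\mathscr T(m,Q)$.
\end{proposition}

\begin{proof}
Consider a closed trajectory of $\Omega$ or $\E$ whose length is within $\tau^{c_0}$ of $\ell(m,Q)$. Let $\alpha^*$ and $(Q',m_1',m_2')$ be given by Lemma \ref{lemma:pseudo}. We have $|m'|\lesssim T$. Indeed, if $\alpha_1^*$ is bounded below, there are $O(T)$ chords, and each one crosses a confocal quadric at most twice. If $\alpha_1^*$ is small, then on a singular stratum the non-degenerate bands $\mathscr B_1,\mathscr B_2$ have $S_i\asymp1$, while on a regular stratum near-criticality gives $m_1'\asymp m_2'$. So there are $O(T^2)$ possibilities for $m'$. Recall also that the numbers $\ell(m,Q)$ are $\gtrsim Q_0^{-3}$ apart.

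Suppose that $Q'<Q_0^{1-\eta_0}$, which includes the case $\alpha_1^*=0$. By \eqref{eq:sard}, each choice of $(Q',m')$ and of a stratum concerns $O(1)$ values of $Q$. We discard these $O(T^2Q_0^{1-\eta_0})$ values.

Suppose that $Q'\geq Q_0^{1-\eta_0}$. Then $\alpha_1^*$ is small. For a regular type, the $u$-derivative of $N'\Sigma+r'S$ is $S_u(r'-N'\omega)$, and $|\omega_u|\gtrsim\eps$, so near-critical points are close to critical points. Hence, for the type of $\alpha^*$,
\[
|\ell(m',Q')-\ell(m,Q)|\leq\tau^{c_0/2}.
\]
By \eqref{eq:lmQ}, this is the situation of Lemma \ref{lemma:primes} with $\gamma=c(m)^3/3$, $\gamma'=c(m')^3/3$ and $\Delta=L(m)-L(m')$. Together with property 2, it shows that each vector $m'$, with a given type, other than $m$ with its own type concerns fewer than $Q_0^{1-\eta_0}$ primes. We discard these too. For the remaining primes, $m'=m$, the types agree, $Q'=Q$, and the caustic parameters are as stated.

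We apply this first to $\E$. The length $\ell(m,Q)$ is isolated among the lengths of closed trajectories, and it is attained only on $\mathscr T(m,Q)$. This set is clean, because the critical point in $(t,u)$ is non-degenerate. By the trace formula for transversally reflected rays \cite{DG,GM}, each connected clean component contributes a singularity with non-zero leading coefficient. The two components are exchanged by a symmetry of $\E$, so their contributions are equal. Hence the wave trace is singular at $\ell(m,Q)$.

By the Poisson relation for strictly convex domains \cite{AM}, $\Omega$ has a closed trajectory of this length, and the first part of the proof applies to it.
\end{proof}

\section{Second variations of the actions}
\label{sec:second}

We write $O_*(\tau^n)$ for $O(\tau^{n-A\eta})$. We will use Lagrange interpolation in the following form. Assume that $|\phi^{(n)}|\leq M$ on an interval of length $s$, and that $|\phi|\leq\delta$ at $n$ points of this interval with mutual distances $\gtrsim s$. Then
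\begin{equation}
\label{eq:interp}
|\phi^{(i)}|\lesssim s^{-i}(\delta+Ms^n),\qquad i\leq n .
\end{equation}

We work in either component of the region $d\geq\rho/2$. There $\G_\Omega$ is a graph $J=j(I,0)+f(I,\theta)$, and $\|f\|_{\C^n}\leq\tau\rho^{-A(n+1)}$ by Lemma \ref{lemma:angles}. Let $\hat f_p(I)$ be the Fourier coefficients of $f$, and put
\[
\mathscr F(I)=\sum_{0<|p|\leq K}\frac{p_1|\hat f_p|^2}{p_0+\omega p_1},
\qquad Z=\hat f_0+\tfrac12\partial_I\mathscr F .
\]

\begin{proposition}
\label{prop:second}
We have $\hat f_0=O_*(\tau^2)$ for $d\geq\rho$. If $\phi(I)$ is supported in $\{d\geq2\rho\}$ and $\|\phi\|_{\C^3}=O_*(1)$, then
\begin{equation}
\label{eq:second}
\int\phi\,\hat f_0\,dI=\frac12\pv\!\int\phi_I\,\mathscr F\,dI+O_*(\tau^3).
\end{equation}
\end{proposition}

\begin{proof}
\textit{Step 1: an interpolating Hamiltonian.} Near $\G_\Omega$, the billiard map of $\Omega$ agrees to infinite order with the time-one map of $\frac23\zeta^{3/2}$, where $\zeta$ is a smooth defining function of $\G_\Omega$ \cite{Melrose76,MM,KP}. The Taylor series of $\zeta$ along $\G_\Omega$ is unique, and each coefficient depends smoothly on finitely many derivatives of the support function. Indeed, if $s$ is the square root of the depth of a line, the billiard map is smooth in $s$, equals the identity at $s=0$, and changes $s$ by $O(s^2)$. So it has a unique formal logarithm. For $\E$ we have $\zeta=t$.

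We replace $\zeta$ by a Taylor polynomial of high order. We can then assume that, for $|t|\leq Q_0^{-1}$, the two maps differ by $O(\tau^{10})$, and that $\zeta-t$ is at most $\tau^{1-o(1)}$ with any prescribed number of derivatives.

Consider the integral of $\beta$ along the path which turns a line around its reflection point, up to the reflected line. The sum of these integrals along a periodic trajectory is its length. Consider also the integral of $\beta$ along the flow, plus $\frac23\zeta^{3/2}$. Each of these two functions is a primitive of the variation of $\beta$ under the corresponding map, and both vanish on $\G_\Omega$. So they agree up to a negligible error. For the trajectory of Proposition \ref{prop:orbit}, this gives
\begin{equation}
\label{eq:length}
\ell(m,Q)=\oint\beta+\tfrac23Q\zeta^{3/2}+O(\tau^5),
\end{equation}
where the loop follows the flow. Reversing time if necessary, we can assume that it lies in the chosen component. Along it, $\theta$ increases by $\pi(N,r)$.

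\textit{Step 2: averaging.} Write the level $\{\zeta=t\}$ as $J=j(I,t)+f(I,\theta,t)$. For $t=0$ this is the function $f$ above. For $I$ within $\sigma^A$ of the value $I_m$ corresponding to $u(m)$, we solve to second order the Hamilton--Jacobi equation
\[
\tilde J+\partial_{\theta_0}W=j(I+\partial_{\theta_1}W,t)+f(I+\partial_{\theta_1}W,\theta,t).
\]
The modes $|p|>K$ of $f$ are $O(\tau^{10})$ by the choice of $B_1$, and the divisors are controlled by property 1 of Lemma \ref{lemma:good_m}. At first order, $\partial_{\theta_1}W$ has Fourier coefficients $p_1\hat f_p/(p_0+\omega p_1)$. Since $j_{II}=-\omega_I$, the second-order term $\frac12j_{II}(\partial_{\theta_1}W)^2+f_I\,\partial_{\theta_1}W$ has average $\frac12\partial_I\mathscr F$. Thus $W$ generates a canonical change of variables in which $\zeta=t+O_*(\tau^3)$ in $\C^1$, where $t$ is the function of the new actions $(\tilde J,I)$ defined by
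\[
\tilde J=j(I,t)+Z(I,t).
\]

The new actions are constant along our loop up to $O_*(\tau^3)$. The fact that the loop closes means that they form a critical point, up to $O_*(\tau^3)$, of
\[
\pi(N\tilde J+rI)+\tfrac23Qt^{3/2}.
\]
The inverse of the Hessian of this function is $O_*(1)$. So \eqref{eq:length} becomes
\begin{equation}
\label{eq:twolengths}
\ell(m,Q)=\crit_t\Big(\tilde L_m(t)+\frac23Qt^{3/2}\Big)+O_*(\tau^3),
\end{equation}
where $\tilde L_m(t)=\crit_I\pi\big(N(j+Z)+rI\big)$.

\textit{Step 3: from billiard trajectories to geodesics.} Put $y=Q^{-2}$ and $t=yt'$. The critical values in \eqref{eq:lmQ} and \eqref{eq:twolengths} become smooth functions of $y\in[0,Q_0^{-2}]$, whose derivatives of order $n$ are $O(T^{A(n+1)})$. By Proposition \ref{prop:orbit} and the prime number theorem, \eqref{eq:twolengths} holds at $n$ well separated values of $y$, for any fixed $n$. We take $n$ large and apply \eqref{eq:interp} at $y=0$. This gives $\tilde L_m(0)=L_m(0)+O_*(\tau^3)$. Expanding the critical value $\tilde L_m(0)$, we obtain at $t=0$
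\begin{equation}
\label{eq:Z}
|Z(I_m)|\leq O_*(1)\,|Z_I(I_m)|^2+O_*(\tau^3).
\end{equation}

\textit{Step 4: interpolation in $I$.} Since $Z_I(I_m)=O_*(\tau)$, Equation \eqref{eq:Z} first gives $\hat f_0(I_m)=O_*(\tau^2)$. The points $u(m)$ are $\sigma$-dense in $\{d\geq\rho\}$. By \eqref{eq:interp}, both $\hat f_0$ and its derivative are $O_*(\tau^2)$ on this set. Then $Z_I(I_m)=O_*(\tau^2)$, and \eqref{eq:Z} improves to $Z(I_m)=O_*(\tau^3)$.

The function $Z$ has at most double poles, at mutual distances at least $K^{-A}$. Take a partition of unity at a scale $K^{-A}$, such that each piece is near at most one pole $I_0$. On such a piece, $(I-I_0)^2Z$, or $Z$ itself if there is no pole nearby, has derivatives of order $n$ bounded by $K^{A(n+1)}$. By \eqref{eq:interp} and the choice of $B_2$, it is $O_*(\tau^3)$ in $\C^3$. Therefore the finite part of $\int\phi Z\,dI$ is $O_*(\tau^3)$. An integration by parts gives \eqref{eq:second}.
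\end{proof}

We now express $f$ in terms of $g$. On $\G$ let $G=h(\nu)g(\nu)$. Since $\alpha_1=-2hD+O(D^2)$, Equation \eqref{eq:graph} gives
\begin{equation}
\label{eq:fG}
f=\xi(u)\,G+O_*(\tau^2)\quad\text{in }\C^2,\qquad
\xi=-\frac2\pi(\Sigma_{\alpha_1}+\omega S_{\alpha_1})=1+O(\eps),
\end{equation}
with $|\xi_u|\lesssim1/|u|$. Comparing the two expressions of the symplectic volume gives $d\mathfrak m=\xi h\,dI\,d\theta$. The bound on first variations extends to the singular levels:

\begin{corollary}
\label{cor:layer}
Let $\psi(u)\,du$ be the image of the measure $g\dm$ by $u$. Then $|\psi|\leq\tau^{2-o(1)}\Lambda$ on the whole of $[q_1,q_3]\setminus\{0\}$.
\end{corollary}

\begin{proof}
By Proposition \ref{prop:second} and \eqref{eq:fG}, $\psi=O_*(\tau^2)$ for $d\geq\rho$. By Lemma \ref{lemma:angles} and the Morse lemma, $\psi$ is smooth up to the ends, and on each side of $0$ it has the form $\psi_1+\psi_2\log|u|$ with $\psi_1,\psi_2$ smooth. The $\C^n$ norms of these smooth functions are at most $\tau^{1-o(1)}$.

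For $d\leq2\rho$ we replace them by Taylor polynomials of degree $n>3/\eta$, with an error $O(\tau^3)$. The result lies in a finite-dimensional space of functions of $d$ which is invariant by dilations. Its values on $[\rho,2\rho]$ therefore control it on $(0,\rho]$, up to a factor $O(\Lambda)$. So $|\psi|\leq O_*(\tau^2)\Lambda$ everywhere. As $\eta$ is arbitrarily small, the result follows.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

It remains to prove \eqref{eq:goal}. We fix $\eta$ and put $\tilde w=\chi w$, where the cut-off $\chi(u)$ vanishes for $d\leq2\rho$, equals $1$ for $d\geq4\rho$, and satisfies $|\chi^{(n)}|\lesssim\rho^{-n}$. Since $w$ vanishes on the separatrix, $|\tilde w_u|\lesssim\eps$ except in the two \textit{end zones}, that is where $2\rho\leq d\leq4\rho$ near an end. There $|\tilde w_u|\lesssim\eps/\rho$. By Lemma \ref{lemma:first_var} and Corollary \ref{cor:layer},
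\[
\pi\A(g)=\int_\G\tilde w\,g\dm+o(\tau^2).
\]
Below, integrals in $I$ or $u$ are summed over the two tori of each level.

Extend $\tilde w$ near $\G$ as a function of $I$, and integrate it, with signs, over the region between $\G$ and $\G_\Omega$. In action-angle variables the result is $4\pi^2\int\tilde w\hat f_0\,dI$. By \eqref{eq:graph} it is also
\[
\int_\G\tilde w\,g\dm+O\Big(\int_\G\big(|\tilde w|(g^2+|\nabla g|^2)+|\partial_D\tilde w|\,g^2\big)\dm\Big)+O_*(\tau^3).
\]
We have $|\partial_DI|\lesssim\Lambda$ everywhere, and $|\partial_DI|\lesssim d^{1/2}$ near the ends. So $|\partial_D\tilde w|\lesssim\eps$ outside the end zones. In the end zones, whose measure is $O(\rho)$, it is $O(\rho^{-1/2})$. The error is therefore $o(\tau^2)$. Using \eqref{eq:second} and \eqref{eq:fG}, we obtain
\begin{equation}
\label{eq:sum}
\pi\A(g)=2\pi^2\sum_{0<|p|\leq K}\pv\!\int\tilde w_u\,\xi^2\,\frac{p_1|\hat G_p|^2}{p_0+\omega p_1}\,du+o(\tau^2).
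\end{equation}
Choose $c_1>0$ such that $\omega\leq\eps/(2c_1)$. We split the sum into three parts.
\vspace{0.2cm}

\textit{The modes with $p_0=0$.} We have
\[
\frac{w_u}{\omega}\,du=-\frac{\pi w_u}{\Sigma_u}\,dI=(8+O(\eps))\,dI .
\]
The terms containing $\chi_u$ contribute at most $\rho\tau^{2-o(1)}$. Near the separatrix this is because $w\chi_u=O(\eps)$ is supported in a set of measure $O(\rho\log\frac1\rho)$. In the end zones we use $\sum_{p_1\neq0}|\hat G_p|^2\lesssim\rho\|G\|_{\C^1}^2$.

Let $G^0$ be the average of $G$ in $\theta_0$. By Lemma \ref{lemma:angles}, it differs from $(\mathscr Rg)(e)$ by $O(\eps\tau)$ in $L^2(\mathfrak m)$. By Parseval's identity, these modes contribute at most
\[
(4+o(1))\int_\G|G^0|^2\dm+o(\tau^2)=8\pi\|\mathscr Rg\|_{L^2(\Sp)}^2+o(\tau^2).
\]

\textit{The modes with $p_0\neq0$ and $|p_1|\leq c_1/\eps$.} The divisors have modulus at least $1/2$. Moreover $\sum|p_1||\hat G_p|^2$ is bounded by the product of the $L^2$ norms of $G$ and $\partial_{\theta_1}G$ on the torus. Since $|\partial_{\theta_1}|\lesssim\Lambda$ and $d\mathfrak m\asymp\Lambda\,du\,d\theta$, the contribution is $O(\eps\tau^2)$ outside the end zones. In the end zones $\sum|p_1||\hat G_p|^2\lesssim\rho\|G\|_{\C^1}^2$, and the contribution is at most $\rho\tau^{2-o(1)}$.
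\vspace{0.2cm}

\textit{The modes with $p_0\neq0$ and $|p_1|>c_1/\eps$.} Let $G^\sharp$ be their sum. The divisors may now vanish, and we use the inequality
\[
\Big|\pv\!\int\frac{\phi_1(y)\phi_2(y)}{y-y_0}\,dy\Big|
\lesssim\|\hat\phi_1\|_{L^1}\|\hat\phi_2\|_{L^1}
\lesssim\prod_{i=1,2}\|\phi_i\|_{L^2}^{1/2}\|\phi_i'\|_{L^2}^{1/2}.
\]
Take a dyadic partition of unity in $d$, and use $y=\omega$ as a variable on each piece. On a piece, $\omega_u$ has a fixed order of magnitude and $|\omega_{uu}|\lesssim|\omega_u|/d$. After summation in $p$, the contribution of a piece is
\begin{equation}
\label{eq:piece}
\lesssim M\,\|G^\sharp\|\,\big(\|\partial_uG^\sharp\|+\|G^\sharp\|/d\big).
\end{equation}
Here the norms are those of $L^2(du\,d\theta)$ on a slightly larger piece, and $M$ bounds both $|\tilde w_u/\omega_u|$ and $d\,|\partial_u(\tilde w_u/\omega_u)|$.

Away from the ends, $M\lesssim d\Lambda^2$, so \eqref{eq:piece} is $O(\Lambda^3\tau\|G^\sharp\|)$ by Lemma \ref{lemma:angles}. On the one hand $\|G^\sharp\|\lesssim\eps\|\partial_{\theta_1}G\|\lesssim\eps\Lambda\tau$. On the other hand $\|G^\sharp\|\lesssim d^{1/4}\|g\|_{L^4}\lesssim d^{1/4}\tau$. The sum over the pieces $d\asymp2^{-k}$ is thus
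\[
\lesssim\tau^2\sum_{k\geq1}k^3\min(\eps k,2^{-k/4})=o(\tau^2).
\]

Near the ends, on the pieces which do not meet the end zones, $M\lesssim1$. We have $\|G^\sharp\|\lesssim\eps d^{1/2}\|\nabla G\|$ and $\|\partial_uG^\sharp\|\lesssim d^{-1/2}\|\nabla G\|$. So \eqref{eq:piece} is $O(\eps\|\nabla G\|^2)$, and the sum over these pieces is $O(\eps\tau^2)$.

On the boundedly many remaining pieces, $M\lesssim1/\rho$. The $1$-jet of $G$ along a critical circle contains only modes with $|p_1|\leq1$. Hence $\|G^\sharp\|\lesssim\rho^{3/2}\|G\|_{\C^2}$ and $\|\partial_uG^\sharp\|\lesssim\rho^{1/2}\|G\|_{\C^2}$, and \eqref{eq:piece} is at most $\rho\tau^{2-o(1)}$.
\vspace{0.2cm}

Inserting the three estimates in \eqref{eq:sum} proves \eqref{eq:goal}. The operator $\mathscr R$ acts on harmonics of degree $k$ as multiplication by the value $P_k(0)$ of the Legendre polynomial, and $|P_k(0)|\leq1/2$ for $k\geq1$. So \eqref{eq:area} and \eqref{eq:goal} give
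\[
\sum_{k\geq2}\Big(\frac{k(k+1)}2-3\Big)\|g_k\|_{L^2}^2\leq o(\tau^2).
\]
The coefficient vanishes for $k=2$, and it is at least $k(k+1)/4$ for $k\geq3$. Since $g_0=g_1=0$, and $\|g_2\|=o(\tau)$ by Proposition \ref{prop:flat}, we conclude that $\tau^2=o(\tau^2)$. This contradicts $\tau>0$, and Theorem \ref{thm:main} is proved. \qed

\end{document}
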